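\documentclass[11pt]{article}
\usepackage{times,geometry,amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\St}{\mathscr{S}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\title{A maximum principle at infinity for minimal hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two connected, proper minimal hypersurfaces of $\R^m$ at positive distance are separated by a slab whose width is that distance. The dimension is arbitrary, no bound on area or curvature is assumed, and arbitrary singularities are allowed. More precisely, two disjoint minimal hypersurfaces that no hyperplane separates approach each other at a rate faster than $1/R$. Under Euclidean area growth we find the optimal exponent, that of the Hardt--Simon foliation. For hypersurfaces with compact boundary, we show that a positive distance is attained on the boundary unless they approach the two faces of a slab.
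\end{abstract}

\tableofcontents

\section{Introduction}

By the strong half-space theorem of D. Hoffman and W.H. Meeks \cite{HM}, two disjoint, connected, properly immersed minimal surfaces of $\R^3$ are parallel planes. Its counterpart for surfaces with boundary is the maximum principle at infinity,
\begin{equation}\label{mpi}
\dist(\Sigma_1,\Sigma_2)=\min\big\{\dist(\partial\Sigma_1,\Sigma_2),\ \dist(\Sigma_1,\partial\Sigma_2)\big\}.
\end{equation}
Both statements fail in $\R^m$ for $m\ge4$, because the catenoid then lies in a slab. For $m\ge8$ there is a second obstruction: the leaves of the foliation around a minimizing cone \cite{BDG,HS} are disjoint, and none of them lies in a half-space. The following results are known.
\begin{itemize}
\item[-] In $\R^3$, \eqref{mpi} was proved for compact boundaries by R. Langevin and H. Rosenberg \cite{LR}, in the case of finite total curvature, and by Meeks and Rosenberg \cite{MR1}. Arbitrary boundaries are treated in \cite{MR2}.
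\item[-] Under assumptions of parabolic type,
\begin{itemize}
\item[-] L. Mazet \cite{Maz1} proved a general half-space theorem in three-manifolds, which J. Espinar and Rosenberg \cite{ER} extended to parabolic minimal hypersurfaces;
\item[-] E.S. Gama, J.H. Lira, L. Mari and A.A. Medeiros \cite{GLMM} proved a barrier principle at infinity for varifolds $\Sigma$ in mean convex domains. In the stationary, mean convex case they require $\int^\infty r\,dr/\|\Sigma\|(B_r)=\infty$. By monotonicity, this excludes every unbounded minimal hypersurface of $\R^m$ with compact boundary when $m\ge4$.
\end{itemize}
\item[-] For $m\le7$, one can minimize area between two disjoint minimal hypersurfaces and apply the stable Bernstein theorem \cite{CL,CLMS,Maz2,HLW} to obtain a separating hyperplane.
\item[-] In arbitrary dimension,
\begin{itemize}
\item[-] J. Chen, N. Gao and J. Ge \cite{CGG} found a separating hyperplane in the presence of $m-3$ independent periods, in their work on Gromov's slab conjecture;
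\item[-] T.H. Colding and W.P. Minicozzi \cite{CM} showed that a power of the distance to one minimal hypersurface is superharmonic on the other.
\end{itemize}
\end{itemize}

Our purpose is to show that, in every dimension and with no assumption on growth or symmetry, \emph{slabs are the only obstruction at positive distance}. We use the following notion, which is a consequence of B. White's definition of an $(m-1,0)$-set \cite{Wh}.

\begin{definition}\label{def_weak}
A non-empty closed set $Z\subset\R^m$ is \emph{weakly minimal outside} a closed set $\Gamma\subset Z$ if
\[
\Tr_{\nabla\varphi(p)^\perp}\nabla^2\varphi(p)\le0
\]
whenever $p\in Z\setminus\Gamma$, $\varphi$ is $C^2$ near $p$, $\nabla\varphi(p)\ne0$ and $\varphi|_Z$ has a local maximum at $p$. If $\Gamma=\varnothing$, we call $Z$ \emph{weakly minimal}.
\end{definition}

Examples are properly immersed minimal hypersurfaces, supports of stationary $(m-1)$-varifolds, and complements of mean convex domains (Lemma \ref{lem_examples}). We say that $Z_1,Z_2$ are \emph{separated by a slab of width $w\ge0$} if, up to a rigid motion, $Z_1\subset\{x_m\le0\}$ and $Z_2\subset\{x_m\ge w\}$. For $w=0$ we say that a hyperplane separates them. We set
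\[
d(R):=\dist\big(Z_1\cap\overline B_R,\,Z_2\cap\overline B_R\big),\qquad
\gamma_m:=\frac{m-3}{2}-\sqrt{\frac{(m-3)^2}{4}-(m-2)}\quad(m\ge8).
\]

\begin{theorem}\label{thm_main}
Let $m\ge3$, and let $Z_1,Z_2\subset\R^m$ be disjoint, connected, weakly minimal sets.
\begin{itemize}
\item[$(\mathbb A)$] If $d:=\dist(Z_1,Z_2)>0$, then $Z_1$ and $Z_2$ are separated by a slab of width $d$.
\item[$(\mathbb B)$] If no hyperplane separates $Z_1$ and $Z_2$, then
\[
d(R)=O\big(R^{-1-2/m^2}\big)\qquad\text{as }R\to\infty.
\]
\item[$(\mathbb C)$] If no hyperplane separates $Z_1$ and $Z_2$, $m\ge8$ and $\HH^{m-1}(Z_1\cap B_R)=O(R^{m-1})$, then
\[
d(R)=O(R^{-\gamma})\qquad\text{for every }\gamma<\gamma_m.
\]
\end{itemize}
\end{theorem}

For instance, a connected, proper minimal hypersurface that lies in no half-space is at distance zero from every other proper minimal hypersurface. The next theorem describes how \eqref{mpi} can fail. We agree that the distance to the empty set is $+\infty$.

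\begin{theorem}\label{thm_bdry}
Let $m\ge4$, and let $Z_1,Z_2\subset\R^m$ be connected and weakly minimal outside compact sets $\Gamma_1,\Gamma_2$. Suppose that $d:=\dist(Z_1,Z_2)>0$. Then either
\[
d=\min\big\{\dist(\Gamma_1,Z_2),\ \dist(Z_1,\Gamma_2)\big\},
\]
or, up to a rigid motion, both of the following hold:
\begin{itemize}
\item[(a)] $(Z_1\cup Z_2)\cap\{\eps\le x_m\le d-\eps\}$ is bounded for every $\eps>0$;
\item[(b)] there are divergent sequences $p_k\in Z_1$, $q_k\in Z_2$ with $(p_k)_m\to0$ and $q_k-p_k\to de_m$.
\end{itemize}
\end{theorem}

\begin{remark}[\textbf{Sharpness}]
For each $m\ge8$, the Hardt--Simon leaves on the two sides of a minimizing quadratic cone have Euclidean area growth, are separated by no hyperplane, and satisfy $d(R)\asymp R^{-\gamma_m}$, see \cite{HS}. Thus $(\mathbb C)$ fails for $\gamma>\gamma_m$. Since $\gamma_m\to1$, the exponent in $(\mathbb B)$ cannot be replaced by a number larger than $1$ that is independent of $m$. A hyperplane and an end of a catenoid show that the second alternative of Theorem \ref{thm_bdry} occurs.
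\end{remark}

\begin{remark}[\textbf{Low dimensions and graphs}]
For $m\le7$ a separating hyperplane always exists, since the hypersurface $S$ in the proof of Theorem \ref{thm_main} is then smooth, and the stable Bernstein theorem applies to it. The new content of Theorem \ref{thm_main} thus lies in the dimensions $m\ge8$, where that theorem is false. When $Z_1$ is an entire minimal graph and $Z_2=Z_1+e_m$, items $(\mathbb B)$ and $(\mathbb C)$ become Bernstein theorems under slow growth of the gradient, as in \cite{CNS,EH1,Si2}.
\end{remark}

\begin{remark}[\textbf{What is not proved}]
We do not know whether $(\mathbb C)$ holds without the area bound. We do not treat noncompact boundaries, higher codimension or curved ambient spaces.
\end{remark}

In the setting of \cite{GLMM}, we obtain a barrier principle with no condition on the mass.

\begin{corollary}\label{cor_barrier}
Let $\Omega\subsetneq\R^m$ be open and mean convex in the barrier sense. Let $\Sigma$ be an $(m-1)$-varifold with zero mean curvature, whose support is connected and lies in $\Omega$ at distance $d>0$ from $\partial\Omega$.
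\begin{itemize}
\item[(i)] If $\Sigma$ has no boundary, the convex hull of $\spt\|\Sigma\|$ lies in $\Omega$, at distance $d$ from $\partial\Omega$.
\item[(ii)] If $m\ge4$ and $\spt\|\partial\Sigma\|$ is compact, then $d=\dist(\spt\|\partial\Sigma\|,\partial\Omega)$, unless $\Omega$ contains a hyperplane minus a compact set.
\end{itemize}
\end{corollary}

\subsection{The smooth case}

To explain the method, imagine that a family of smooth minimal hypersurfaces interpolates between $Z_1$ and $Z_2$, with normal speed bounded below. The speed is a positive Jacobi field $u$. The functions $|A|^\alpha u^{-\beta}$, where $A$ is the second fundamental form, then satisfy differential inequalities that force $A$ to vanish.

In general there is no such family. Area minimizers between $Z_1$ and $Z_2$ may be singular, and they satisfy no evident area bound on large balls. We replace the family with one smooth object: a minimal graph in $\R^{m+1}$ of height $0$ on $Z_1$ and $T$ on $Z_2$. The key point is that it can be taken with Lipschitz constant $T/\dist(Z_1,Z_2)$. This turns the distance into a global lower bound for a Jacobi field. As $T\to\infty$, the middle part of the graph tends to a vertical cylinder, which we show to be flat.

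Graphs of this kind, with barriers built from distance functions and an estimate based on Simons' identity, appear in \cite{CGG}. There the curvature is controlled by the cubic volume growth of $\R^3\times\mathbb T^{m-3}$. Our curvature estimates descend from R. Schoen, L. Simon and S.-T. Yau \cite{SSY} and from K. Ecker and G. Huisken \cite{EH1,EH2}; see also \cite{Ly}. To pass the exponent $1$ in $(\mathbb B)$ we observe that $\alpha$ may exceed $\beta$ by a multiple of $\sqrt\beta$. The proof of $(\mathbb C)$ adapts to our graphs the decay argument of Simon \cite{Si2} and the eigenvalue bound of J. Simons and J. Zhu \cite{Sim,Zhu}. For area minimizers, related separation estimates are in \cite{CMS}.

\section{Preliminaries}

As in \cite{GLMM}, an open set $\Omega$ is \emph{mean convex in the barrier sense} if the following holds for all $p\in\partial\Omega$ and $\eps>0$. There is a smooth connected open set $O$, disjoint from $\Omega$, with $p\in\partial O$, whose outer unit normal $\nu$ satisfies $\dv_{\partial O}\nu(p)<\eps$.

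\begin{lemma}\label{lem_examples}
The following sets are weakly minimal:
\begin{itemize}
\item[(i)] the support of an $(m-1)$-varifold with zero mean curvature, outside its generalized boundary;
\item[(ii)] the complement of an open set that is mean convex in the barrier sense, and each connected component of this complement;
\item[(iii)] the neighbourhood $Z^s=\{\dist(\cdot,Z)\le s\}$ of a weakly minimal set $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi,p$ be as in Definition \ref{def_weak}. In case (i), White \cite{Wh} proved that, at a local maximum of a $C^2$ function on the support, the sum of the $m-1$ smallest eigenvalues of the Hessian is non-positive. Apply this to $\varphi+s(\varphi-\varphi(p))^2$ and let $s\to\infty$.

In case (ii), necessarily $p\in\partial\Omega$, and $\overline O$ lies in the component containing $p$. Hence $\nabla\varphi=|\nabla\varphi|\nu$ at $p$, and
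\[
0\ge\Delta_{\partial O}\varphi\ge\Tr_{\nu^\perp}\nabla^2\varphi-\eps|\nabla\varphi|\qquad\text{at }p.
\]
In case (iii), choose $z\in Z$ with $|p-z|\le s$. The restriction of $\varphi(\cdot+p-z)$ to $Z$ has a local maximum at $z$.
\end{proof}

On a minimal hypersurface of $\R^{k+1}$, a \emph{Jacobi field} is a solution of $\Delta u+|A|^2u=0$. A \emph{supersolution} is a locally Lipschitz function with $\Delta u+|A|^2u\le0$ weakly. Where $A\ne0$, Simons' inequality \cite{Sim,SSY} reads
\begin{equation}\label{simons}
\Delta\log|A|\ge-|A|^2-\Big(1-\frac2k\Big)\big|\nabla\log|A|\big|^2 .
\end{equation}
On the regular part of a minimal cone one also has, in the weak sense \cite[App. B]{Si1},
\begin{equation}\label{simons_cone}
\Delta|A|+|A|^3\ge 2|A|/|x|^2 .
\end{equation}

For $U\subset\R^{k+1}$ open, let $\St_k(U)$ be the class of supports $M$ of stationary integral $k$-varifolds in $U$ with two properties. First, $M$ is smooth and embedded outside a closed set $\sing M$ of Hausdorff dimension at most $k-7$. Second, $M$ is stable: $\int|A|^2\phi^2\le\int|\nabla\phi|^2$ for Lipschitz $\phi$ with compact support in $\reg M=M\setminus\sing M$. We use four standard facts.

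\begin{itemize}
\item[(S1)] (Schoen--Simon \cite{SS}.) A sequence of two-sided $M_j\in\St_k(U)$ with locally bounded areas subconverges, as varifolds and in the local Hausdorff sense, to some $M\in\St_k(U)$. Near each point of $\reg M$, for large $j$, $M_j$ consists of finitely many graphs, the \emph{sheets}, which converge smoothly to $M$.

\item[(S2)] For compact $K\subset U$ there are Lipschitz functions $0\le\chi_i\le1$ that vanish near $K\cap\sing M$, tend to $1$ on $\reg M$, and satisfy $\int_{M\cap K}(1+|A|^2)|\nabla\chi_i|^2\to0$.

Indeed, cover $K\cap\sing M$ by finitely many balls with $\sum r_l^{k-4}$ small, and take the minimum of the associated cut-offs. The area bound gives the claim without $|A|^2$. Hence stability holds across $\sing M$, so $\int_{B_r}|A|^2\le Cr^{k-2}$, and the full claim follows.

\item[(S3)] The connected components of $M$ are locally finite, belong to $\St_k(U)$, and have connected regular part.

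Indeed, each component of $\reg M$ is stationary by (S2), so these are locally finite by monotonicity. Their closures are disjoint by Ilmanen's theorem \cite{Il}: two stationary integral $k$-varifolds in $U$ whose supports meet in an $\HH^{k-2}$-null set have disjoint supports.

\item[(S4)] Let $M'$ be a component of $M$. If $A=0$ on $\reg M'$, then by the constancy theorem $M'$ is a component of the intersection of $U$ with a hyperplane, and $M'\subset\reg M$. If $U=U'\times\R$ and $e_{k+1}$ is tangent to $\reg M'$, then the first variation along the fields $\phi\,e_{k+1}$ shows that $M'=S\times\R$, with $S\in\St_{k-1}(U')$.
\end{itemize}

\begin{lemma}\label{lem_jacobi}
Let $M_j\to M$ as in (S1), with $M_j$ smooth. Let $v_j>0$ be Jacobi fields on $M_j$ with $v_j(X_j)\le2$, where $X_j\to X\in U$, and let $M'$ be the component of $M$ containing $X$. For $Y\in\reg M'$, let $\underline v_j(Y)$ be the least value of $v_j$ on the sheets over $Y$. Then a subsequence of $\underline v_j$ converges, locally uniformly on $\reg M'$, to a finite supersolution $v\ge0$.
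\end{lemma}

\begin{proof}
Choose $\rho$ so that $\overline B_{2\rho}(X)\subset U$ meets no other component of $M$. The function $(4-v_j)_+$ is subharmonic. By the mean value inequality, $\{v_j<4\}\cap B_\rho(X_j)$ has area at least $\omega_k\rho^k/2$. For large $j$, a small neighbourhood of $\sing M\cap\overline B_{2\rho}(X)$ contains less area of $M_j$ than this. Hence, along a subsequence, $v_j<4$ at points converging to a point of $\reg M'$.

The Harnack and Schauder estimates on each sheet show that the functions $\log\underline v_j$ are locally equi-Lipschitz. As $\reg M'$ is connected, $\underline v_j$ is locally bounded and subconverges. Locally, the limit is the minimum of finitely many Jacobi fields.
\end{proof}

\section{Construction of the barrier}

We write the minimal surface equation as
\[
\MM[f]:=\Delta f-\frac{\nabla^2f(\nabla f,\nabla f)}{1+|\nabla f|^2}=0.
\]

\begin{proposition}\label{prop_graph}
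Let $Z_1,Z_2\subset\R^m$ be weakly minimal outside $\Gamma_1,\Gamma_2$, with $d=\dist(Z_1,Z_2)>0$. Set $r_i=\dist(\cdot,Z_i)$ and
\[
D=\big\{x\notin Z_1\cup Z_2\ :\ \dist(x,\Gamma_i)>\min\{r_i(x),d\}\ \text{ for }i=1,2\big\}.
\]
For every $T>0$ there is a $(T/d)$-Lipschitz function $f:\R^m\to[0,T]$ such that $f=0$ on $Z_1$, $f=T$ on $Z_2$, and $f$ is a smooth solution of $\MM[f]=0$ in $D$.
\end{proposition}

\begin{proof}
Put $L=T/d$ and
\[
\psi^+=L\min\{r_1,d\},\qquad\psi^-=T-L\min\{r_2,d\}.
\]
These functions are $L$-Lipschitz and $0\le\psi^-\le\psi^+\le T$. Both equal $0$ on $Z_1$ and $T$ on $Z_2$.

We first check that $\MM[\psi^+]\le0$ in $D$ in the viscosity sense. Let $\varphi$ touch $\psi^+$ from below at $x\in D$. If $r_1(x)\ge d$, then $\varphi$ has a local maximum at $x$, and we are done. Otherwise let $z\in Z_1$ be a nearest point to $x$, so that $z\notin\Gamma_1$, and put $e=(x-z)/|x-z|$. Since $\varphi$ touches $L|\cdot-z|$ from below, $\nabla\varphi(x)=Le$ and $\nabla^2\varphi(e,e)\le0$ at $x$. For $z'\in Z_1$ near $z$,
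\[
\varphi(z'+x-z)\le Lr_1(z'+x-z)\le L|x-z|=\varphi(x).
\]
Thus $\Tr_{e^\perp}\nabla^2\varphi(x)\le0$ by Definition \ref{def_weak}, and $\MM[\varphi](x)\le0$. In the same way, $\MM[\psi^-]\ge0$ in $D$.

We now solve a double obstacle problem on all of $\R^m$. Let $\mathscr F$ be the family of continuous functions $v\le\psi^+$ that satisfy $\MM[v]\ge0$ in the viscosity sense on $\{v>\psi^-\}$. It contains $\psi^-$. Set $f=\sup_{v\in\mathscr F}v$.

If $v\in\mathscr F$ and $h\in\R^m$, then $v_h=v(\cdot+h)-L|h|$ belongs to $\mathscr F$. Indeed, as $\psi^\pm$ are $L$-Lipschitz, $v_h\le\psi^+$, and $v_h(x)>\psi^-(x)$ implies $v(x+h)>\psi^-(x+h)$. Therefore $f$ is $L$-Lipschitz.

By the two standard steps of Perron's method \cite[Sec. 4]{CIL}, $f$ is a subsolution on $\{f>\psi^-\}$ and a supersolution on $\{f<\psi^+\}$. At a point of $D$ where $f=\psi^-$, a function touching $f$ from above also touches $\psi^-$ from above. The analogous remark holds for $\psi^+$. Hence $f$ is a viscosity solution in $D$.

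Finally, on a ball $B\Subset D$ let $g$ be the classical solution with $g=f$ on $\partial B$, see \cite[Thm. 16.9]{GT}. On any smaller ball, $\MM[g-\eps e^{\mu x_1}]<0$ if $\mu$ is large and then $\eps$ is small. So $f-g$ cannot have a positive maximum. Similarly it has no negative minimum, and $f=g$ is smooth.
\end{proof}

\section{Approximation}\label{sec_approx}

In this section $Z_1,Z_2\subset\R^m$ are disjoint closed sets, and $U_j$ are open sets increasing to $U$. The Lipschitz functions $f_j:U_j\to[0,T_j]$ equal $0$ on $Z_1$ and $T_j$ on $Z_2$, and they solve $\MM[f_j]=0$ in $U_j\setminus(Z_1\cup Z_2)$. We write $W_j=\sqrt{1+|\nabla f_j|^2}$. We are given points $x_j\to x_\infty\in U$ such that, with $t_j=f_j(x_j)$,
\[
t_j\to\infty,\qquad T_j-t_j\to\infty,\qquad W_j(x_j)\to\infty.
\]
Set
\[
G_j=\big\{(x,f_j(x)-t_j):\ 0<f_j(x)<T_j\big\},\qquad o_j=(x_j,0),\qquad u_j=\frac{W_j(x_j)}{W_j}.
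\]
Then $G_j$ is a smooth minimal hypersurface, closed in $U_j\times(-t_j,T_j-t_j)$. The function $u_j$ is a positive Jacobi field on it, so $G_j$ is stable. Note that $u_j(o_j)=1$.

\begin{proposition}\label{prop_limit}
Up to a subsequence, $G_j$ converges as in (S1) to some $G\in\St_m(U\times\R)$. The component of $G$ through $(x_\infty,0)$ is a cylinder $S\times\R$ with $S\in\St_{m-1}(U)$. On its regular part, $\underline u_j$ converges locally uniformly to a finite supersolution.
\end{proposition}

\begin{proof}
Let $B_{2\rho}(z)\Subset U$ be disjoint from $Z_2$, and fix $s\in\R$. Let $\eta$ be a cut-off supported in $B_{2\rho}(z)$ and equal to $1$ on $B_\rho(z)$. For large $j$, the function $\eta\min\{(f_j-t_j-s+\rho)_+,2\rho\}$ vanishes near $Z_1$. We use it to test $\dv(\nabla f_j/W_j)=0$. Since $W_j\le1+|\nabla f_j|^2/W_j$, we obtain
\begin{equation}\label{area}
\HH^m\Big(G_j\cap\big(B_\rho(z)\times(s-\rho,s+\rho)\big)\Big)\le\omega_m\rho^m+2\rho\int|\nabla\eta|\le C_m\rho^m .
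\end{equation}
If the ball is disjoint from $Z_1$ instead, use $\eta\min\{(t_j+s+\rho-f_j)_+,2\rho\}$. Every point of $U$ is the centre of a ball of one of these two types. So (S1) and Lemma \ref{lem_jacobi} apply.

The vertical component of the normal to $G_j$ is $u_j/W_j(x_j)$. It tends to zero on the sheets where $u_j$ is least, and we conclude by (S4).
\end{proof}

\begin{proposition}\label{prop_sep}
Suppose that $U=\R^m$ and that $Z_1,Z_2$ are connected. Suppose also that there are $p\in Z_1$ and $q\in Z_2$ with $x_j\in[p,q]$ and $\langle\nabla f_j(x_j),q-p\rangle>0$ for all $j$. If $S$ is a hyperplane, then it separates $Z_1$ and $Z_2$.
\end{proposition}

\begin{proof}
Let $S=\{x_m=0\}$, and let $B'_\rho$ denote balls in $S$. By (S1) and (S4), for each $\rho$ there is $\delta>0$ with the following property. For large $j$, in the box $B'_\rho\times(-\delta,\delta)\times(-1,1)$, the hypersurface $G_j$ consists of $\vartheta$ ordered sheets converging smoothly to $S\times\R$. The number $\vartheta$ does not depend on $\rho$.

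The function $F_j(x,y)=f_j(x)-t_j-y$ vanishes in the box exactly on the sheets, and it changes sign across each of them. It is negative over $Z_1$ and positive over $Z_2$. Along a subsequence, its pattern of signs does not depend on $j$.

We claim that, if $F_j<0$ in the layer between two consecutive sheets, then $S\subset Z_1$. Otherwise, take a small closed disc in $S\setminus Z_1$, and consider the part of the layer over this disc with $|y|<1/2$. For large $j$ its closure avoids $(Z_1\cup Z_2)\times\R$. There the unit field $\nabla F_j/|\nabla F_j|$ is smooth and divergence free, and on both sheets it is the outer normal. The area of the sheets is bounded below, while the lateral area tends to zero. This contradicts the divergence theorem. In the same way, a layer where $F_j>0$ forces $S\subset Z_2$. Hence $\vartheta\le2$.

If $\vartheta=2$, suppose for instance that $F_j<0$ in the layer. Then $S\subset Z_1$. Moreover, the part of $Z_1$ in $B'_\rho\times(-\delta,\delta)$ lies in the layer for all large $j$, hence in $S$. So $S$ is open and closed in $Z_1$, that is, $Z_1=S$. The connected set $Z_2$ lies on one side of it.

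If $\vartheta=1$, we may assume that $F_j>0$ on the side of the sheet where $x_m$ is larger. Then $Z_1$ avoids $B'_\rho\times(0,\delta)$ for each $\rho$, so $Z_1\cap\{x_m>0\}$ is open and closed in $Z_1$. Likewise, $Z_2\cap\{x_m<0\}$ is open and closed in $Z_2$. Since $\nabla f_j(x_j)/W_j(x_j)\to e_m$, we have $p_m\le q_m$. As $x_\infty\in[p,q]\cap S$, this gives $p_m\le0\le q_m$. By connectedness, both sets above are empty.
\end{proof}

\section{Estimates at infinity for Jacobi fields}

\begin{theorem}[\textbf{Curvature estimates}]\label{thm_curv}
Let $M\subset\R^{k+1}$, $k\ge2$, be a smooth minimal hypersurface with a Jacobi field $u>0$.
\begin{itemize}
\item[(i)] Let $\alpha>2$ and $\beta\ge0$ satisfy
\begin{equation}\label{range}
(\alpha-\beta-2)^2<\frac8k(\beta+1).
\end{equation}
Then, for every Lipschitz $\eta\ge0$ with compact support in $M$,
\[
\int_M|A|^{\alpha+2}u^{-\beta}\eta^{\alpha+2}\le C(k,\alpha,\beta)\int_Mu^{-\beta}|\nabla\eta|^{\alpha+2}.
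\]
\item[(ii)] If $X_0\in M$, $M$ is closed in $B_\rho(X_0)$, and $u\ge u_0>0$, then
\[
|A|(X_0)\le\frac{4\sqrt k}{\rho}\,\frac{u(X_0)}{u_0}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) Put $\Phi=|A|^\alpha u^{-\beta}$, $a=\nabla\log|A|$ and $b=-\nabla\log u$, so that $\dv b=|A|^2+|b|^2$. Since $\alpha>2$, the field $V=\Phi(a+\lambda b)$ is $C^1$, and it vanishes to first order where $A=0$. By \eqref{simons}, for $\lambda>1$,
\[
\dv V\ge\Phi\Big[(\lambda-1)|A|^2+\Big(\alpha-1+\frac2k\Big)|a|^2+(\beta+\lambda\alpha)\langle a,b\rangle+\lambda(\beta+1)|b|^2\Big].
\]
For $\lambda=1$, the quadratic form in $(a,b)$ is positive definite exactly when
\[
(\alpha+\beta)^2<4(\beta+1)\Big(\alpha-1+\frac2k\Big),
\]
and this is \eqref{range}. So for some $\lambda>1$ we have $\dv V\ge c\,\Phi(|A|^2+|a|^2+|b|^2)$. Multiplying by $\zeta^2$, integrating by parts and using Young's inequality gives
\[
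\int\Phi|A|^2\zeta^2\le C\int\Phi|\nabla\zeta|^2.
\]
Take $\zeta=\eta^{(\alpha+2)/2}$ and apply H\"older's inequality.

(ii) We may assume that $u_0=2$ and, by decreasing $\rho$ slightly, that $M\cap\overline B_\rho(X_0)$ is compact. Put $w=u-1\ge1$ and $F=|A|/w$. Then
\[
-\Delta\log w=|A|^2+F^2w+|\nabla\log w|^2.
\]
For any vectors $b,\xi$ we have $|b|^2-(1-\frac2k)|b+\xi|^2\ge-\frac{k-2}{2}|\xi|^2$. Hence \eqref{simons} gives, where $F>0$,
\[
\Delta\log F\ge F^2-\frac{k-2}{2}|\nabla\log F|^2.
\]
Let $\eta=\rho^2-|X-X_0|^2$, so that $\Delta\eta=-2k$ and $|\nabla\eta|\le2\rho$. At a positive maximum of $F\eta$,
\[
F^2\eta^2\le\frac k2|\nabla\eta|^2+2k\eta\le4k\rho^2.
\]
Thus $F(X_0)\le2\sqrt k/\rho$.
\end{proof}

For $M\subset\R^{m+1}$ we write $\Theta(r)=\HH^m(M\cap B_r)/(\omega_mr^m)$.

\begin{theorem}[\textbf{Decay}]\label{thm_decay}
Let $m\ge8$, $0<\gamma<\gamma_m$ and $\Lambda>0$. There is $N\ge2$ with the following property. Let $M\ni0$ be a smooth minimal hypersurface, closed in $B_N\subset\R^{m+1}$, with $u=\langle\nu,e_{m+1}\rangle>0$. If
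\[
u(0)\le\frac1N,\qquad\Theta(N)\le\Lambda,\qquad\Theta(N)-\Theta(1/N)\le\frac1N,\qquad\sup_{M\cap B_1}|A|\ge1,
\]
then $\inf_{M\cap B_s}u\le s^{-\gamma}\inf_{M\cap B_1}u$ for some $s\in[2,N]$.
\end{theorem}

\begin{proof}
Suppose that there are counterexamples $M_j$ with $N=j$. By (S1) and monotonicity, they subconverge to a cone $K\in\St_m(\R^{m+1})$. It is not a hyperplane, for otherwise the convergence would be smooth and $\sup_{B_1}|A|\to0$. Lemma \ref{lem_jacobi}, applied to $u/\inf_{B_1}u$, gives a supersolution $v$ on $\reg K$ with
\begin{equation}\label{vlower}
v(X)\ge\max\{2,|X|\}^{-\gamma}.
\end{equation}
Since $\inf_{B_1}u\to0$ and $v$ is finite, $e_{m+1}$ is tangent to $\reg K$. So $K=\mathbf C\times\R$ for a non-flat cone $\mathbf C\in\St_{m-1}(\R^m)$.

Write $X=(x,y)$, $r=|x|$ and $\varrho=|X|$, and fix $\sigma\in(\gamma,\gamma_m)$. The function $\psi=|A|r^{1-\sigma}$ is homogeneous of degree $-\sigma$. By \eqref{simons_cone} on $\mathbf C$,
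\[
\Delta\psi+|A|^2\psi\ge c_0\,\psi/r^2,\qquad c_0=\sigma^2-(m-3)\sigma+m-2>0.
\]
On the link $K_1=K\cap\partial B_1$, where $r\le1$, this gives
\[
\Delta_{K_1}\psi+|A|^2\psi\ge(\mu+c_0)\psi,\qquad\mu=\sigma(m-2-\sigma).
\]
Hence, for Lipschitz $\chi$ with compact support in $\reg K_1$,
\begin{equation}\label{test}
\int_{K_1}\big(|\nabla(\psi\chi)|^2-|A|^2\psi^2\chi^2\big)\le-(\mu+c_0)\int_{K_1}\psi^2\chi^2+\int_{K_1}\psi^2|\nabla\chi|^2.
\end{equation}

Now $K_1$ is the spherical suspension of the link $\mathbf C_1$ of $\mathbf C$. Take $\chi=\xi(r/\eps)\chi_i(x/r)$, where $\xi$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$, and $\chi_i$ are the cut-offs of (S2), constructed on $\mathbf C_1$. Since $2\sigma<m-3$, the last integral in \eqref{test} is at most
\[
C\eps^{m-3-2\sigma}\int_{\mathbf C_1}|A|^2+C\int_{\mathbf C_1}|A|^2|\nabla\chi_i|^2,
\]
which can be made arbitrarily small. So on some smooth domain $\mathcal D\Subset\reg K_1$ the first Dirichlet eigenvalue of $-\Delta-|A|^2$ is less than $-\mu$. Let $\phi\ge0$ be a first eigenfunction. The function $\bar v(\varrho)=\int_{\mathcal D}v(\varrho\omega)\phi(\omega)\,d\omega$ satisfies, weakly on $(0,\infty)$,
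\[
\bar v''+\frac{m-1}{\varrho}\bar v'+\frac{\mu}{\varrho^2}\bar v\le0.
\]
This says that $\varrho^\sigma\bar v$ is a concave function of $\tau=\varrho^{2+2\sigma-m}\in(0,\infty)$. Being positive, it is nondecreasing in $\tau$, hence bounded as $\varrho\to\infty$. This contradicts \eqref{vlower}.
\end{proof}

\begin{theorem}[\textbf{Planar ends}]\label{thm_ends}
Let $n\ge3$, and let $S\in\St_n(\R^{n+1}\setminus\overline B_{R_0})$ be connected and two-sided. Assume that, for some $\rho_0>0$, the areas of $S\cap B_{\rho_0}(z)$ with $|z|\ge2R_0$ are uniformly bounded. Suppose that $\reg S$ carries a supersolution $u$ with
\[
\inf u>0,\qquad|A|\le Cu/|x|\quad\text{for }|x|\ge2R_0.
\]
If $S\cap\overline B_{2R_0}=\varnothing$, then $S$ is a hyperplane. Otherwise, outside a ball, $S$ is a finite union of smooth graphs over exterior domains of hyperplanes, each asymptotic to its hyperplane.
\end{theorem}

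\begin{proof}
\emph{Finite total curvature.} Put $\theta=1-2/n\in(0,1)$ and $w=(|A|^\theta-\eps u)_+$ for $\eps>0$. Since $|A|^\theta\le C'u|x|^{-\theta}$ for $|x|\ge 2R_0$, the function $w$ has bounded support. By \eqref{simons}, $\Delta|A|^\theta\ge-\theta|A|^{2+\theta}$ where $A\ne0$. Hence $\Delta w\ge-\theta|A|^2w$ weakly on $\{w>0\}$. Testing with $w\zeta^2$ and using stability for $w\zeta$, we get
\[
(1-\theta)\int|A|^2w^2\zeta^2\le\int w^2|\nabla\zeta|^2
\]
whenever $w\zeta$ has compact support in $\reg S$.

Take $\zeta=\zeta_0\chi_i$, where $\zeta_0$ vanishes on $B_{3R_0/2}$ and equals $1$ outside $B_{2R_0}$, and $\chi_i$ is as in (S2). Note that $w^2\le1+|A|^2$. Letting $i\to\infty$ and then $\eps\to0$, we obtain
\begin{equation}\label{ftc}
\int_{S\setminus B_{2R_0}}|A|^{s}\le C\int_S(1+|A|^2)|\nabla\zeta_0|^2<\infty,\qquad s=2+2\theta=4-\frac4n<n.
\end{equation}
If $S$ avoids $\overline B_{2R_0}$, the middle term vanishes, and $S$ is a hyperplane by (S4). From now on we assume that $S$ meets $\overline B_{2R_0}$.

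Let $z_i\in S$ diverge. By (S1), \eqref{ftc} and (S4), the translates $S-z_i$ subconverge near the origin to a flat limit, and the convergence is smooth. Thus $S$ is smooth outside a ball and $|A|\to0$ at infinity. In particular, $|A|^n$ is integrable outside a ball.

\emph{The ends.} What follows is essentially Anderson's argument \cite{An}. For large $|x|$, the maximum of $|A|\dist(\cdot,\partial B)$ on $B=B_{|x|/2}(x)$ is less than $1$. Otherwise, rescaling at a maximum point would give $\int_{S\cap B}|A|^n\ge c(n)>0$. So $|A|\le2/|x|$. The mean value inequality for $\Delta|A|^s\ge-s|A|^2|A|^s$ and \eqref{ftc} now give $|A|^s\le C|x|^{-n}$. Hence $|A|\le C|x|^{-1-\delta}$ for some $\delta\in(0,1)$.

Choose a large regular value $R$ of $|x|$, so that $h=|x|^2/2$ has Hessian at least $1/2$ on $E=S\setminus B_R$. Critical points of $h$ in $E$ are nondegenerate minima. Under the downward gradient flow, their basins and the set of points that reach $\partial B_R$ partition $E$ into open sets. Every component of $E$ meets $\partial B_R$, so there are no critical points. Thus $E$ has finitely many components, each a product of a connected section with a half-line.

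Along a gradient line with arclength $\sigma$ we have $\sigma/2\le|\nabla h|\le|x|\le R+\sigma$. Integrating the curvature bound, we find that $\langle x,\nu\rangle=O(|x|^{1-\delta})$ and that $\nu$ converges along the line, with error $O(|x|^{-\delta})$. The section of a component at radius $r$, rescaled to the unit sphere, therefore has second fundamental form $O(r^{-\delta})$. Its diameter is bounded by Myers' theorem. It follows that $\nu$ has a single limit $e$ on the component, and that $\langle x,e\rangle=o(|x|)$.

So the projection to $e^\perp$ is a finite covering over the exterior of a large ball, which is simply connected. Each end is thus a minimal graph of bounded slope over an exterior domain of $\R^n$. For $n\ge3$, such a graph is asymptotic to a hyperplane \cite[Prop. 3]{Sch}.
\end{proof}

\section{Proof of Theorems \ref{thm_main}, \ref{thm_bdry} and Corollary \ref{cor_barrier}}

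\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\gamma=1+2/m^2$ in case $(\mathbb B)$, and let $0<\gamma<\gamma_m$ in case $(\mathbb C)$. We assume that
\begin{equation}\label{slow}
R_j^\gamma\,d(R_j)\to\infty\qquad\text{for some sequence }R_j\uparrow\infty,
\end{equation}
and we find a separating hyperplane.

Fix $p\in Z_1$ and $q\in Z_2$, and put $\ell=|p-q|$. For large $j$, we have $0<d(R_j)\le\ell$. The sets $Z_i\cap\overline B_{R_j}$ are weakly minimal outside $Z_i\cap\partial B_{R_j}$. We apply Proposition \ref{prop_graph} to them with $T_j=R_j$, and obtain functions $f_j$ as in Section \ref{sec_approx}, with $U_j=B_{R_j/2}$.

On some subinterval of $[p,q]$, the function $f_j$ goes from $R_j/3$ to $2R_j/3$ while staying between these values. So there is $x_j\in[p,q]$ with
\[
t_j=f_j(x_j)\in[R_j/3,2R_j/3],\qquad\langle\nabla f_j(x_j),q-p\rangle\ge R_j/3.
\]
For large $j$, $G_j$ is closed in $B_{R_j/4}(o_j)$, and
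\begin{equation}\label{Wbounds}
W_j(x_j)\ge\frac{R_j}{3\ell},\qquad W_j\le\frac{2R_j}{d(R_j)},\qquad u_j\ge\frac{d(R_j)}{6\ell}.
\end{equation}
Pass to a subsequence, and let $S\times\R$ be the cylinder of Proposition \ref{prop_limit}. By (S4) and Proposition \ref{prop_sep}, it suffices to prove that $A=0$ on $\reg S$.

\medskip\noindent\emph{Case $(\mathbb B)$.} Choose $\beta=m^3/2-1$ and $\alpha=\beta+2m$. For $k=m$, condition \eqref{range} becomes $4(m-1)^2<4m^2$, so it holds. The area element of $G_j$ is $W_j\,dx$, so \eqref{Wbounds} gives
\[
\int_{G_j}u_j^{-\beta}\le W_j(x_j)^{-\beta}\,\big(\sup W_j\big)^{\beta+1}\,\omega_mR_j^m\le CR_j^{m+1}d(R_j)^{-\beta-1}.
\]
By Theorem \ref{thm_curv}(i) with a linear cut-off, and by \eqref{slow},
\[
\int_{G_j\cap B_{R_j/8}(o_j)}|A|^{\alpha+2}u_j^{-\beta}\le CR_j^{m-1-\alpha}d(R_j)^{-\beta-1}=C\Big(R_j^{1+2/m^2}d(R_j)\Big)^{-m^3/2}\longrightarrow0.
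\]
Near each regular point of $S\times\R$, the function $u_j$ is bounded on one of the sheets. Hence $A=0$ there.

\medskip\noindent\emph{Case $(\mathbb C)$.} Let $\Theta_j(r)$ be the density ratio of $G_j$ at $o_j$. We first show that
\begin{equation}\label{density}
\Theta_j(r)\le\Lambda\qquad\text{for }r\le R_j/8,
\end{equation}
with $\Lambda$ independent of $j$. By monotonicity we may assume $r\ge1$. Cover $Z_1\cap\overline B_{2r}(x_j)$ by finitely many small balls that nearly realize its Hausdorff measure. This gives a Lipschitz function $0\le\chi\le1$ that vanishes near that set, equals $1$ on $\{f_j\ge t_j-r\}$, and satisfies $\int|\nabla\chi|\le Cr^{m-1}$. Let $\eta$ be a cut-off supported in $B_{2r}(x_j)$ and equal to $1$ on $B_r(x_j)$. Testing the equation with $\eta\chi\min\{(t_j+r-f_j)_+,2r\}$, as in \eqref{area}, proves \eqref{density}.

Suppose that $S$ is not flat. Then there is $r_0\ge1$ such that $\sup_{G_j\cap B_{r_0}(o_j)}|A|\ge1/r_0$ for all large $j$. Let $N$ be given by Theorem \ref{thm_decay}, take $j$ so large that $W_j(x_j)\ge N$, and set $\mu_j(r)=\inf_{G_j\cap B_r(o_j)}u_j\le1$. Starting from $r_0$, and as long as $Nr_i\le R_j/8$, we define $r_{i+1}$ as follows.
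\begin{itemize}
\item[-] If $\Theta_j(Nr_i)-\Theta_j(r_i/N)\le1/N$, we apply Theorem \ref{thm_decay} to $(G_j-o_j)/r_i$. It gives $r_{i+1}\in[2r_i,Nr_i]$ with $r_{i+1}^\gamma\mu_j(r_{i+1})\le r_i^\gamma\mu_j(r_i)$.
\item[-] Otherwise we put $r_{i+1}=2r_i$, and then $r_{i+1}^\gamma\mu_j(r_{i+1})\le2^\gamma r_i^\gamma\mu_j(r_i)$.
\end{itemize}
The intervals $[r_i/N,Nr_i]$ overlap at most $1+2\log_2N$ times. By \eqref{density}, the second case occurs at most $N\Lambda(1+2\log_2N)$ times. At the last step, therefore, $\mu_j(r_i)\le CR_j^{-\gamma}$ with $C$ independent of $j$. By \eqref{Wbounds}, this contradicts \eqref{slow}.

\medskip\noindent\emph{Case $(\mathbb A)$.} For $s<d/2$, the neighbourhoods $Z_1^s,Z_2^s$ are connected, weakly minimal and at positive distance. By $(\mathbb B)$, a hyperplane separates them. So there is a unit vector $e_s$ with $\langle e_s,q-p\rangle\ge2s$ for all $p\in Z_1$ and $q\in Z_2$. Let $s\to d/2$ along a sequence for which $e_s$ converges.
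\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bdry}]
Assume that $d<\min\{\dist(\Gamma_1,Z_2),\dist(Z_1,\Gamma_2)\}$.

\medskip\noindent\emph{Step 1: the distance is attained.} Suppose that $0\in Z_1$ and $de_m\in Z_2$. Let $f$ be the $1$-Lipschitz function given by Proposition \ref{prop_graph} for $T=d$. The set
\[
E=\{z\in e_m^\perp:\ z\in Z_1,\ z+de_m\in Z_2\}
\]
is closed and non-empty. We show that it is open.

Let $z\in E$. At $x=z+se_m$ with $0\le s\le d$ we have $f(x)=s$ and
\[
\dist(x,\Gamma_1)\ge\dist(Z_2,\Gamma_1)-(d-s)>s\ge r_1(x).
\]
Similarly, $\dist(x,\Gamma_2)>r_2(x)$. Hence $f$ is a smooth solution, away from $Z_1\cup Z_2$, near the closure of a thin cylinder $\mathcal C=B'_\delta(z)\times(0,d)$.

Consider the set of points of $\mathcal C\setminus(Z_1\cup Z_2)$ where $f=x_m$ and $\nabla f=e_m$. It contains the axis. It is open, by the strong maximum principle for $\partial_mf\le1$. It is closed in $\mathcal C$, because $0<f<d$ at its limit points. So $f=x_m$ on $\mathcal C$. At the points of the two bases, $f$ has an extremum and a nonzero one-sided derivative, so it is not smooth there. The bases therefore lie in $Z_1$ and $Z_2$, respectively.

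Thus $E=e_m^\perp$. The open slab $\{0<x_m<d\}$ avoids $Z_1\cup Z_2$, and (a), (b) hold.

\medskip\noindent\emph{Step 2: leaves.} We may now assume that there are divergent sequences $p_k\in Z_1$, $q_k\in Z_2$ with $|p_k-q_k|\to d$. Let $B_{R_0}$ contain the closed $d$-neighbourhood of $\Gamma_1\cup\Gamma_2$, and put $U=\R^m\setminus\overline B_{R_0}$. We may assume that the segments $I_k=[p_k,q_k]$ avoid $\overline B_{2R_0}$.

Let $f_j$ be given by Proposition \ref{prop_graph} for $T_j=jd$. Up to a subsequence, $f_j/j$ converges locally uniformly to a $1$-Lipschitz function $g$, with $g=0$ on $Z_1$ and $g=d$ on $Z_2$. Call $t\in(0,d)$ \emph{good} if $\{g=t\}$ has measure zero and each $I_k$ contains a point $z_k(t)\in\{g=t\}$ where $g|_{I_k}$ has a nonzero derivative. Almost every $t$ is good, because a Lipschitz function on an interval maps its critical points and its points of non-differentiability to a null set.

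Fix a good $t$, and let $S_t\subset\{g=t\}$ be the support in $U$ of the perimeter measure of $\{g>t\}$. Fix $k$. By the mean value theorem and a diagonal argument, there are $c>0$ and points $x_j\in I_k$ with $x_j\to z_k(t)$ and $|\nabla f_j(x_j)|\ge cj$. Then $t_j/j\to t$, and Proposition \ref{prop_limit} applies with $U_j=U$.

The subgraphs $\{y<f_j-t_j\}$ converge in $L^1_{\rm loc}$ to $\{g>t\}\times\R$. They locally minimize perimeter over $U\setminus(Z_1\cup Z_2)$, so their perimeter measures converge as well \cite[Thm. 21.14]{Mag}. Moreover, $G_j$ accumulates only over $\{g=t\}$. Hence $G=S_t\times\R$ with multiplicity one, for every $k$. In particular, $S_t\in\St_{m-1}(U)$ is two-sided and contains $z_k(t)$. Let $S^k$ be the component containing this point. Since every ball of radius less than $d/2$ avoids $Z_1$ or $Z_2$, \eqref{area} gives the uniform area bound required in Theorem \ref{thm_ends}.

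As $W_j\le2j$, we have $u_j\ge c/2$. Theorem \ref{thm_curv}(ii), with $\rho=|x|/2$, shows that the limit $v$ of $u_j$ is a Jacobi field on $\reg S^k\times\R$ with
\[
v\ge c/2,\qquad|A|(x)\le C\,v(x,y)/|x|\quad\text{for }|x|\ge2R_0.
\]
Put $u(x)=\inf_yv(x,y)$. By the Harnack and Schauder estimates, $|\nabla\log v|$ is bounded over compact subsets of $\reg S^k$, so $u$ is locally Lipschitz. It is the infimum of the vertical translates of $v$, hence a supersolution on $\reg S^k$, and it satisfies the same two bounds. Thus Theorem \ref{thm_ends} applies to each $S^k$.

\medskip\noindent\emph{Step 3: the slab.} We claim that, along a subsequence, there is a hyperplane $P_t$ such that
\begin{equation}\label{Pt}
\dist(z_k(t),P_t)\to0,\qquad g(x)\to t\quad\text{as }x\to\infty\text{ in }P_t.
\end{equation}
By (S3), only finitely many components of $S_t$ meet $\partial B_{2R_0}$. If infinitely many $S^k$ are among them, then infinitely many $z_k(t)$ lie on one planar end, and \eqref{Pt} follows. Otherwise, almost all $S^k$ are hyperplanes. They avoid $Z_1\cup Z_2$ and cross $I_k$, so they separate the connected sets $Z_1$ and $Z_2$. Hence they all meet the segment $I_1$. By (S3), infinitely many of them coincide, and \eqref{Pt} follows again.

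The claim applies to every subsequence of $(p_k,q_k)$. By a diagonal argument, \eqref{Pt} holds along one subsequence for all $t$ in a countable dense set of good values. Let $s<t$ be two of them. By \eqref{Pt}, $P_s\cap P_t$ is bounded, so $P_s$ and $P_t$ are parallel. Their distance is at least $t-s$, since $g$ is $1$-Lipschitz. On the other hand, $|z_k(t)-p_k|\ge t$ and $|q_k-z_k(t)|\ge d-t$, so that
\begin{equation}\label{zk}
|z_k(t)-p_k|\to t,\qquad|q_k-z_k(t)|\to d-t.
\end{equation}
Hence $|z_k(t)-z_k(s)|\to t-s$, and $\dist(P_s,P_t)=t-s$.

Up to a rigid motion, therefore, $P_t=\{x_m=t\}$ for all these $t$. By density and the Lipschitz bound, $g-x_m\to0$ uniformly as $x\to\infty$ in $\{0\le x_m\le d\}$. This proves (a). Taking $t$ close to $0$ and to $d$ in \eqref{Pt} and \eqref{zk}, we get $(p_k)_m\to0$ and $(q_k)_m\to d$. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_barrier}]
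(i) Let $Z$ be a component of $\R^m\setminus\Omega$. By Lemma \ref{lem_examples} and Theorem \ref{thm_main}$(\mathbb A)$, $\spt\|\Sigma\|$ lies in a half-space at distance at least $d$ from $Z$. So does its convex hull.

(ii) Suppose that $d<\dist(\spt\|\partial\Sigma\|,\partial\Omega)$. Take $Z_1=\spt\|\Sigma\|$, $\Gamma_1=\spt\|\partial\Sigma\|$, $Z_2=\R^m\setminus\Omega$ and $\Gamma_2=\varnothing$. Steps 1 and 2 above do not use that $Z_1,Z_2$ are connected. Step 1 yields a slab in $\Omega$. Step 2 yields a hyperplane along which $g\to t<d$ at infinity, and this lies in $\Omega$ outside a compact set.
\end{proof}

\end{document}
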